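# A Parameterized Algorithm for Planar Disjoint Paths with Terminals on Few Faces

Claude

*Autonomous unpublished manuscript*

## Abstract

Given a planar graph on $n$ vertices and $k$ pairs of terminals, Planar Disjoint Paths asks for $k$ vertex-disjoint paths, one joining each pair. Lokshtanov, Misra, Pilipczuk, Saurabh and Zehavi [STOC 2020] solved it in time $2^{O(k^2)}n^{O(1)}$. We show that $k$ can be replaced in this bound by the number $h$ of faces needed to cover the terminals. That is, the problem has a deterministic $2^{O(h^2)}n^{O(1)}$-time algorithm, however many pairs there are. Schrijver [DCG 1991] gave a polynomial-time algorithm for each fixed $h$, but to our knowledge fixed-parameter tractability in $h$ was not known. Our proof uses no treewidth reduction. It guesses the topology of fewer than $h$ paths and leaves all the others to an integer program.

## 1 Introduction

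An instance of Disjoint Paths consists of an undirected graph $G$ on $n$ vertices and $k$ disjoint pairs $\{s_i,t_i\}$ of vertices, called terminals. A solution is a family of $k$ vertex-disjoint paths, the $i$-th of which joins $s_i$ to $t_i$. The problem is NP-complete even on planar graphs [16]. Robertson and Seymour [19] proved that it is fixed-parameter tractable (FPT) in $k$, and the dependence on $k$ was recently brought down to $2^{2^{\mathrm{poly}(k)}}$ [3].

Better bounds are known for Planar Disjoint Paths, where $G$ is planar. Adler et al. [1] obtained running time $2^{2^{O(k)}}n^2$, and Lokshtanov et al. [15] obtained $2^{O(k^2)}n^{O(1)}$. Cho, Oh and Oh [4] then made the dependence on $n$ linear, and Włodarczyk and Zehavi [23] recovered the bound of [15] through kernelization. Cho, Oh and Wiederrecht [5] extended it to surfaces. All these bounds are exponential in the number of pairs.

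A second line of work measures an instance by the number $h$ of faces needed to cover the terminals. Robertson and Seymour [18] solved the cases of one and two faces. Schrijver [21] gave a polynomial-time algorithm for every fixed $h$, with an exponent that grows with $h$. Such growth can be unavoidable: Planar Steiner Tree is FPT in the number of terminals but W[1]-hard in $h$ [11]. We show that for disjoint paths it can be avoided.

**Theorem 1.1.** *Planar Disjoint Paths can be solved deterministically in time $2^{O(h^2)}n^{O(1)}$, where $h$ is the least number of faces, over all plane embeddings of $G$, that cover the terminals. The number of pairs is unrestricted.*

Since $h\le 2k$, this contains the main theorem of [15]. It also gives polynomial time for any number of pairs whenever $h=O(\sqrt{\log n})$.

**Known Techniques and Obstacles for the Parameter $h$.** The algorithms of [4, 15] reduce the treewidth to $2^{O(k)}$ and then list homotopy classes of solutions. Neither step survives when only $h$ is bounded.

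1. **The treewidth cannot be bounded in terms of $h$.** The $k$ rows of a $k\times k$ grid form a unique solution that uses every vertex, although $h=1$. Cavallaro et al. [3] reduce the treewidth to $\mathrm{poly}(k)2^{\mathrm{poly}(h)}$, and $(k+\mathrm{tw})^{O(h)}$ homotopy classes are known to suffice [5]. Together, these bounds still leave a factor $k^{O(h)}$.
2. **The pairs do not determine the topology.** A face with terminals may lie between any two of many parallel paths, or under any of many paths that return to the face they started from. There can be $k^{\Omega(h)}$ such arrangements before any winding is considered.

**Our Methods.** From [15] we take the plan of measuring a solution against a Steiner tree of the radial graph and controlling its winding in rings by maximum flows. The latter idea goes back to Cygan et al. [6]. From Schrijver we take the description of topology by words in a free group [22] and the use of inequalities with two variables [21].

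For the first obstacle, we bound the crossings of each path separately. The topological step is an exchange argument of Schaefer and Štefankovič [20]. Erickson and Nayyeri [9] used it to find shortest *non-crossing walks* with terminals on $h$ faces in time $2^{O(h^2)}n\log k$, and a related rerouting of parallel segments appears in Mazoit's work [17]. Walks may overlap, so the additional work for us is to find room for the exchange in the graph.

For the second obstacle, we show that the arrangement need not be guessed. It affects the inequalities only through $O(h)$ integer parameters. We find these by working in one residue class at a time, in the spirit of [8, 14].

We have not optimized the polynomial factor, and for the parameter $k$ the algorithm of [4] remains faster in $n$. We do not treat surfaces of positive genus.

## 2 Overview

**The Skeleton.** View the $h$ faces as vertices and the pairs as edges, and fix a spanning forest. Its edges are the *skeleton pairs*. Once we cut along their paths, every other path is separating. Hence the other paths are described by a map from the faces of $G$ to a tree that does not increase distances. The existence of such a map is a condition on pairwise distances. In Section 5 we use this to test a proposed topology of the skeleton in time $h^{O(h)}n^{O(1)}$.

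**Few Crossings.** We cut the sphere along a minimum Steiner tree and choose a solution that meets the tree as little as possible. If two short intervals of the tree are far apart, no path runs between them more than $2^{O(h)}$ times. Summing over all distance scales bounds the essential crossings of each path by $2^{O(h)}\log^{O(1)}n$, except where it spirals (Section 6).

**Spirals.** Long spirals occur only in $O(h\log n)$ rings. In each ring, the number of turns can be brought within a constant of a number computed from the graph alone (Section 7). This leaves $(2^h\log n)^{O(h)}$ topologies to test (Section 8), which is within the claimed bound.

## 3 Preliminaries

**Planarity.** Plane graphs are drawn on the sphere. A *corner* is an angle between consecutive edges at a vertex. The *radial graph* of a connected plane graph has a node for each vertex and each face, and an edge for each corner. A curve is *normal* if it meets the graph only in vertices.

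**Proposition 3.1** ([18]). *Let $K$ be drawn in a closed disc, meeting the boundary only in vertices of degree 1, and let $N$ be a non-crossing matching on some of these vertices. The pairs of $N$ can be joined by vertex-disjoint paths if and only if every normal curve with both ends on the boundary, off $K$, passes at least as many vertices as there are pairs separated by its ends.*

**Trees.** Consider a locally finite tree with metric $d$, rooted at a vertex or at an end, and a family $(c_i)$ of vertices called *centers*. A vector $r=(r_i)$ of *radii* in $\mathbb Z_{\ge0}\cup\{\infty\}$, not all infinite, is *admissible* if $r_i+r_j\ge d(c_i,c_j)$ for all $i,j$. By the Helly property of subtrees, the vertices within distance $r_i$ of every $c_i$ then form a nonempty finite subtree $B(r)$. Let $\mathrm{top}(r)$ be its vertex nearest to the root.

**Lemma 3.2.** *If $r,r'$ are admissible and differ by at most $m\in\mathbb Z_{\ge0}$ in every coordinate, then $d(\mathrm{top}(r),\mathrm{top}(r'))\le m$.*

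*Proof.* The ball of radius $m$ around a vertex of $B(r)$ meets every ball defining $B(r')$. By the Helly property it meets $B(r')$, and the same holds with $r,r'$ exchanged. Thus the depths of the two tops differ by at most $m$, which suffices if one is an ancestor of the other. Otherwise their distance equals the distance between $B(r)$ and $B(r')$. ∎

**Integer Programs.** A *literal* is a variable or its negation. A *unit inequality* has the form $y+y'\le c$, with literals $y,y'$ and an integer $c$. We write $y\le c$ as $y+y\le 2c$. A system of unit inequalities defines a digraph on the literals, in which $y+y'\le c$ gives arcs $-y\to y'$ and $-y'\to y$ of weight $c$. A walk of weight $c$ from $y$ to $y'$ proves $y'-y\le c$.

**Proposition 3.3** ([21]; see also [13]). *A system of unit inequalities has no integer solution if and only if its digraph has a closed walk of negative weight, or has walks from $y$ to $-y$ and from $-y$ to $y$ whose weights are odd and sum to zero. A solution or such an obstruction can be found in polynomial time.*

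**Proposition 3.4** ([10]). *An integer linear program with $q$ variables and size $s$ can be solved in time $q^{O(q)}s^{O(1)}$.*

**Lemma 3.5.** *Consider a system of unit inequalities of size $s$ whose right-hand sides are affine functions, with integer coefficients, of $u\in\{0,\dots,k\}^q$. In time $q^{O(q)}(s+k)^{O(1)}$ we can decide whether it has an integer solution for some $u$.*

*Proof.* Guess $u$ modulo 2. We maintain a list, initially empty, of inequalities satisfied by all feasible $u$ of this parity. In each round we find a vector $u$ of this parity that satisfies the list and minimizes $\sum_i u_i^2$. Since $u_i^2=\max_{0\le m\le k}(2mu_i-m^2)$, this is an integer linear program with $2q$ variables. If there is no such vector, the guess fails.

Otherwise we apply Proposition 3.3 at $u$, and accept if it finds a solution. For a negative closed walk, we add the inequality that its weight is at least 0. For two odd walks, we add the inequality that their weights sum to at least 2. This is valid because both weights remain odd throughout the parity class, and they are upper bounds on $-2y$ and $2y$. In both cases the current $u$ is cut off.

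The minimum never decreases and is at most $qk^2$. No two vectors chosen at the same minimum value are congruent modulo 4, since their midpoint would have been a better choice than the earlier one. Hence there are at most $2^q(qk^2+1)$ rounds. ∎

## 4 Preprocessing to Obtain a Skeleton

An optimal embedding and face cover can be found in time $2^{O(h)}n^{O(1)}$ [2]. We reject if some pair is split between components of $G$. Otherwise we treat the components separately, which does not increase $h$. So assume that $G$ is connected and simple.

Assign each terminal to one covering face that contains it, and forget unused faces. In each remaining face put a new vertex, called a *hole*, and join it to its terminals by *terminal edges*. Call the result $G^+$. A face of $G^+$ incident with a hole is a *gap*; it has exactly one corner at a hole. Let $\Sigma$ be the sphere with a small open disc removed around each hole. We extend the paths of a solution by their terminal edges, so that they become disjoint arcs in $\Sigma$.

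The *demand graph* $M$ has the holes as vertices and one edge, possibly a loop, for each pair. Each hole inherits a cyclic order of its edges from $G^+$. A solution is a plane drawing of $M$ with these orders. We therefore reject unless they make every component $A$ of $M$ a plane graph. Each gap $p$ at a hole of $A$ then determines a face $\tau(p)$ of $A$, and every face of $A$ arises in this way.

**Definition 4.1 (Skeleton).** Fix a spanning tree in each component $A$ of $M$. The pairs in these trees are the *skeleton pairs*; there are fewer than $h$ of them. The duals of the other edges of $A$ form a tree $T_A$ on the faces of $A$. A *letter* $b$ is an orientation of the dual of a skeleton edge. Its tail is $g_b$ and its reverse is $b^{-1}$. Let $F$ be the free group of reduced words in the letters.

## 5 Layouts and Their Types

### 5.1 Layouts

A *gluing* is a tree $T$ that is a union of edge-disjoint copies of the trees $T_A$, one for each $A$. Adding the duals of the skeleton edges to $T$ gives a graph $D$. Its universal cover $\widetilde T$ consists of a copy $wT$ for each $w\in F$, together with a *bridge* $(w,b)$ from $wg_b$ to $wb\,g_{b^{-1}}$ for each $w$ and each letter $b$. The group $F$ acts freely on $\widetilde T$, and the path from $wT$ to $w'T$ has $|w^{-1}w'|$ bridges. We identify $T$ with $1T$ and write $d_T$ for distance in $\widetilde T$.

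**Definition 5.1 (Layout).** A *layout* consists of a gluing and a map from the dual of $G^+$ to $D$. The map sends faces to vertices and dual edges to walks of length at most one, subject to two conditions.

- **(L1)** Each gap $p$ goes to $\tau(p)$. The dual of each terminal edge goes to the dual of its pair, with the same orientation.
- **(L2)** For each $v\in V(G)$, the image of the closed dual walk around $v$ lifts to a closed walk in $\widetilde T$ that stays within one edge.

A curve in $\Sigma$ that avoids the vertices crosses a sequence of edges, so a layout maps it to a walk in $D$. The letters on this walk form the *word* of the curve, an element of $F$. By (L2), homotopic curves have the same word.

**Definition 5.2 (Arc System, Type).** An *arc system* is a family of disjoint simple arcs in $\Sigma$, one for each skeleton pair, joining the points where its terminal edges meet $\partial\Sigma$. It also assigns a word to each curve, by recording the crossings. The *type* of a layout or an arc system is the function giving the words of all curves that start and end on $\partial\Sigma$, inside gaps.

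**Lemma 5.3.** *Every solution defines a layout that gives each curve the same word as the skeleton paths do. Conversely, if a layout exists, then a solution exists.*

*Proof.* A solution draws $M$ on the sphere. In the dual of this drawing, the non-skeleton edges form a spanning tree, which is a gluing. Send each face of $G^+$ to the region containing it, and the dual of each used edge to the dual of its pair.

Conversely, let $E_i$ be the set of edges whose duals a layout sends to the dual of pair $i$. By (L2), each vertex of $G$ meets at most one set $E_i$ and has even degree in it. By (L1), the terminal edges in $E_i$ are exactly those of pair $i$. So $E_i$ contains a path in $G$ from $s_i$ to $t_i$, and these paths are disjoint. ∎

### 5.2 Testing a Type

This subsection proves the following lemma.

**Lemma 5.4.** *There is an algorithm that, given a drawing of size $s$ of an arc system $\Lambda$, runs in time $h^{O(h)}(n+s)^{O(1)}$. It accepts if some layout has the type of $\Lambda$, and it accepts only if a solution exists.*

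**Potentials.** Choose a point in each face of $G^+$, on $\partial\Sigma$ if the face is a gap. For every two corners at a vertex $v\in V(G)$, join their faces by a *link* drawn through these corners and $v$. Label it by its word with respect to $\Lambda$, which we take in general position. A *potential* for a gluing $T$ is a map $\Phi$ from the faces to $V(\widetilde T)$ such that

- $\Phi(p)=\tau(p)$ for every gap $p$, and
- $d_T(\Phi(f),w\Phi(f'))\le1$ for every link from $f$ to $f'$ with word $w$.

A potential gives a layout. Indeed, each dual edge is homotopic to a link between consecutive corners, and we send it to the projection of the path from $\Phi(f)$ to $w\Phi(f')$. Condition (L2) holds because vertices of a tree at pairwise distance at most 1 lie in one edge. Condition (L1) holds because the dual of a terminal edge is homotopic to an arc of $\partial\Sigma$.

Conversely, a layout of the type of $\Lambda$ gives a potential. Take a curve from a gap $p$ to $f$, with word $w$ with respect to $\Lambda$. Lift its image under the layout, starting at $\tau(p)$ and ending at $y$, say. Put $\Phi(f)=w^{-1}y$. Since the types agree, this does not depend on the curve.

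Subdivide each link into an unlabeled edge of length 1 followed by edges of length 0 with one letter each. Call the resulting graph $H$. Its cover $\widetilde H$ has nodes $(w,x)$ for $w\in F$ and $x\in V(H)$, and traversing an edge multiplies $w$ on the right by its label. A potential is the same as an $F$-equivariant 1-Lipschitz map $\widetilde H\to\widetilde T$ sending each $(1,p)$ to $\tau(p)$.

The graph $\widetilde H$ is connected: the skeleton is a forest, so $\Sigma\setminus\Lambda$ is connected and each letter is the word of a loop. For nodes $x,y$ of $H$, let $\mathrm{dist}(x,y)$ denote the distance from $(1,x)$ to $(1,y)$. It is the length of a shortest walk in $H$ whose word reduces to 1. These words form a context-free language, so the distance is computable in polynomial time [12].

A *portal* of a letter $b$ is a directed edge $x$ of $H$ labeled $b$. Its reverse $\bar x$ is a portal of $b^{-1}$. In distances, a portal stands for its tail.

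**The System.** There are too many gluings to try, so we guess only the following information.

**Definition 5.5 (Shape).** A *shape* consists of a tree $S$ with at most $6h$ nodes, nonempty edge-disjoint subtrees $S_A$ covering $S$, and a node $\alpha_b\in S_A$ for each letter $b$ of each component $A$.

There are $h^{O(h)}$ shapes. For a fixed shape we introduce:

- a parameter in $\{0,\dots,k\}$ for each edge of $S$, writing $u(\alpha,\beta)$ for the sum along the path from $\alpha$ to $\beta$;
- a variable $r_{\alpha,p}$ for each component $A$, each node $\alpha\in S_A$ and each gap $p$ of $A$;
- a variable $z_x$ for each portal $x$.

For a gap $p$ of $A$ and a node $\beta$, put $\ell(p,\beta)=r_{\alpha,p}+u(\alpha,\beta)$, where $\alpha$ is the node of $S_A$ nearest to $\beta$. For gaps $p,p'$ of different components $A,A'$, put $\ell(p,p')=r_{\alpha,p}+u(\alpha,\alpha')+r_{\alpha',p'}$, where $\alpha\in S_A$ and $\alpha'\in S_{A'}$ are nearest to each other. For gaps of the same component $A$, let $\ell(p,p')$ be the distance from $\tau(p)$ to $\tau(p')$ in $T_A$.

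The constraints are as follows.

1. For $\alpha,\beta\in S_A$ and gaps $p,p'$ of $A$: $\ r_{\alpha,p}+r_{\alpha,p'}\ge\ell(p,p')$ and $r_{\beta,p}-r_{\alpha,p}\le u(\alpha,\beta)$. Also $r_{\alpha_b,p}=0$ whenever $\tau(p)=g_b$ in $T_A$.
2. For portals $x,y$ of the same letter: $\ z_x+z_{\bar x}=1$ and $z_x-z_y\le\mathrm{dist}(x,y)$.
3. For portals $x,y$ of different letters $b,b'$: $\ z_x+z_y+u(\alpha_b,\alpha_{b'})\le\mathrm{dist}(x,y)$.
4. For a portal $x$ of $b$ and a gap $p$: $\ z_x+\ell(p,\alpha_b)\le\mathrm{dist}(x,p)$.
5. For gaps $p,p'$: $\ \ell(p,p')\le\mathrm{dist}(p,p')$.

These are unit inequalities with at most $6h$ parameters. The algorithm applies Lemma 3.5 to every shape. Lemma 5.4 follows from the next two claims.

**Claim 5.6.** *If a potential exists, then the system of some shape has an integer solution.*

*Proof.* In its gluing $T$, select all vertices $g_b$, all vertices shared by two trees $T_A$, and one arbitrary vertex. At most $3h$ vertices are selected. Let $S$ be the subtree they span, with unselected vertices of degree 2 suppressed, and let $S_A$ be its part in $T_A$. Put $\alpha_b=g_b$, let $u$ record the true lengths, and put $r_{\alpha,p}=d_T(\alpha,\tau(p))$. All expressions $u$ and $\ell$ are now true distances, so constraints 1 and 5 hold.

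For a node $v$ of $\widetilde H$ and a bridge $\varepsilon$, let $\zeta(v,\varepsilon)$ be the distance from $\Phi(v)$ to the tail of $\varepsilon$. Take it with a plus sign if $\Phi(v)$ is on the head side of $\varepsilon$, and with a minus sign otherwise. This function is 1-Lipschitz in $v$. For the reverse bridge $\bar\varepsilon$, and for $b\ne b'$, it satisfies
$$\zeta(v,\varepsilon)+\zeta(v,\bar\varepsilon)=1,\qquad \zeta(v,(w,b))+\zeta(v,(w,b'))\le-d_T(g_b,g_{b'}).\tag{$*$}$$
Moreover, $\zeta((1,p),(1,b))=-d_T(\tau(p),g_b)$. Hence setting $z_x=\zeta((1,x),(1,b))$ for each portal $x$ of $b$ satisfies constraints 2, 3 and 4. ∎

**Claim 5.7.** *If the system of some shape has an integer solution, then a potential exists.*

*Proof.* We first build the gluing. Root each $T_A$, and map $\alpha\in S_A$ to $\mathrm{top}((r_{\alpha,p})_p)$, with centers $\tau(p)$. The radii are admissible by constraint 1. For each node of $S$, identify its images in the different trees $T_A$. The incidence graph between the subtrees $S_A$ and the nodes of $S$ is a tree, so the result is a gluing $T$. The node $\alpha_b$ goes to $g_b$. By Lemma 3.2, the expressions $u$ and $\ell$ are upper bounds on the corresponding distances in $T$.

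Next we recover $\zeta$. A node $(w',x)$ is *behind* a bridge if $w'T$ lies on its tail side, and *beyond* it otherwise. A walk in $\widetilde H$ changes sides of $\varepsilon=(w,b)$ only through the portals of $b$ based at $w$. With $x$ ranging over the portals of $b$, define
$$\zeta(v,\varepsilon)=\begin{cases}\max_x\big(z_x-\mathrm{dist}(v,(w,x))\big)&\text{if $v$ is behind }\varepsilon,\\ \min_x\big(z_x+\mathrm{dist}(v,(w,x))\big)&\text{if $v$ is beyond }\varepsilon.\end{cases}$$
By constraint 2, the value at both ends of a portal $x$ is $z_x$. So $\zeta$ is 1-Lipschitz in $v$. Constraint 2 also gives the first part of $(*)$.

The second part follows from constraint 3 and the triangle inequality if $v$ is behind both bridges. Otherwise, say $v$ is beyond $(w,b)$ and hence behind $(w,b')$. Let the portal $y$ attain $\zeta(v,(w,b'))$. A shortest walk from $(w,y)$ to $v$ uses a portal $x$ of $b$ based at $w$. The sum in $(*)$ is then at most $z_x+z_y-\mathrm{dist}(x,y)$, and constraint 3 applies again. Finally, constraint 4 gives
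$$\zeta((w,p),(w,b))\le-d_T(\tau(p),g_b).\tag{$**$}$$

Fix $v$, and call a bridge *positive* if $\zeta(v,\varepsilon)\ge1$. By $(*)$, exactly one direction of each bridge is positive, and $\zeta(v,\cdot)$ strictly decreases along the bridges of any path. Following positive bridges therefore leads to a unique copy $wT$ that no positive bridge leaves. Write $w=w(v)$.

Root $T$. Give each center $g_b$ the radius $-\zeta(v,(w,b))$, and each center $\tau(p)$ the radius $\mathrm{dist}(v,(w,p))$. These radii $r$ are admissible by $(*)$, $(**)$, the Lipschitz property and constraint 5. Put $\Phi(v)=w\cdot\mathrm{top}(r)$. This map is equivariant, and by $(**)$ it sends $(1,p)$ to $\tau(p)$.

It remains to check the Lipschitz condition on an edge $vv'$. If $w(v)=w(v')$, it follows from Lemma 3.2. Otherwise every bridge $\varepsilon$ on the way from $w(v)T$ to $w(v')T$ has $\zeta(v,\varepsilon)\le0$ and $\zeta(v',\varepsilon)\ge1$. So the edge has length 1, and these values are exactly 0 and 1. By strict decrease, there is only one such bridge. The two radii of value zero force $\Phi(v)$ and $\Phi(v')$ to be its ends. ∎

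## 6 Existence of a Solution with Few Crossings

If $h=1$, the only arc system is the empty one. In Sections 6–8 we assume $h\ge2$.

### 6.1 The Steiner Tree

Let $\Gamma$ be the radial graph of $G^+$, with metric $d$. Let $R$ be a subtree of $\Gamma$ that contains all holes and has the fewest edges. It is computable in time $3^hn^{O(1)}$ [7]. Its *junctions* are the holes and the nodes of degree at least 3. They split $R$ into at most $2h$ paths, called *branches*.

For a branch $e$, number its nodes $0,\dots,L$. Deleting its edges and inner nodes leaves two trees, $R^-\ni0$ and $R^+\ni L$. By minimality, $e$ is a shortest path between them. This gives the following.

**Observation 6.1.** *For nodes $x,y$ of $e$, we have $d(x,R^-)=x$, $d(x,R^+)=L-x$ and $d(x,y)=|x-y|$.*

Cutting $\Sigma$ along $R$ gives a disc $\Delta$, in whose boundary each branch appears as a left and a right *side*. Let $d_\Delta\ge d$ be the metric of $\Gamma$ cut open along $R$.

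Suppose a solution exists. Fix a solution $\mathcal P$ that uses the fewest vertices of $G$ lying on $R$. The nodes of $R$ cut its paths into *pieces*, which are non-crossing curves in $\Delta$. A piece is *local* if both its ends are inner nodes of the same branch, and *global* otherwise. A *skeleton piece* is a piece of a skeleton path.

### 6.2 Rerouting in a Rectangle

We begin with the topological step. It applies the exchange of [20] to whole classes of parallel arcs.

**Lemma 6.2.** *Let $\gamma$ be a simple curve in the interior of $\Sigma$ that crosses $\mathcal P$ transversally and crosses some path at least $2^{3h}+2$ times. Cut the paths at $\gamma$. We can discard a nonempty set of segments running from $\gamma$ to $\gamma$, and rejoin the rest in a thin neighborhood of $\gamma$, to obtain disjoint arcs with the original pairs of ends.*

*Proof.* If two consecutive crossings belong to the same arc, shortcut that arc along $\gamma$. So suppose this never happens.

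Call an arc *essential* if it does not cut a disc off $\Sigma$. The arcs in a cut-off disc have a tree as their dual. Thus $\gamma$ cannot enter such a disc and later leave it, since it would cross some arc twice in a row. Hence the frequently crossed arc is essential, and between any two of its crossings $\gamma$ meets only essential arcs.

By Euler's formula, disjoint essential arcs in $\Sigma$ form at most $3h$ classes of parallel arcs. Each class lies in a strip, its *ribbon*, and the ribbons are disjoint. The curve $\gamma$ cannot turn back inside a ribbon. So it makes at least $2^{3h}$ consecutive complete crossings of ribbons. Two prefixes of this sequence have the same parity vector. Therefore some nonempty subcurve $\gamma'$ consists of complete crossings and crosses each ribbon an even number of times.

Collapse each ribbon to one oriented arc, and let $B$ be a thin disc around $\gamma'$. Number the passages of each arc through $B$ in their order along the arc. Let passage $i$ enter at $p_i^-$ and leave at $p_i^+$. The segments from $p_{2i-1}^+$ to $p_{2i}^-$, taken over all arcs, are disjoint curves in the complement of $B$ in the sphere. So their pairs of ends do not cross on $\partial B$. Reflecting in $\gamma'$ shows that the pairs $\{p_{2i-1}^-,p_{2i}^+\}$ do not cross either. Discard the former segments and join the latter pairs inside $B$.

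Finally, thicken the arcs back into ribbons. The sphere is orientable and all retained segments keep their direction. So every path keeps its position in its ribbon, and hence its ends. ∎

**Lemma 6.3.** *Let $I,J$ be subpaths of sides, each consisting of at most $m$ inner nodes of a branch, with $d_\Delta(I,J)\ge4m+2$. Then each path of $\mathcal P$ has at most $2^{3h}+1$ pieces from $I$ to $J$.*

*Proof.* Suppose otherwise. The first and last of all pieces from $I$ to $J$, together with parts of $I$ and $J$, bound a closed disc $\Omega\subseteq\Delta$. Every piece in $\Omega$ has both ends in $I\cup J$, so there are at most $2m$ of them.

Let $K$ be the part of $G$ in $\Omega$, where each edge ending on $I\cup J$ receives its own copy of that end. Enlarge $\Omega$ by an empty thin strip along each of its two bounding pieces. Now $K$ meets the boundary only in vertices of degree 1.

Draw $\gamma$ across $\Omega$ so that it crosses each piece from $I$ to $J$ once and meets no other piece. Apply Lemma 6.2. Inside $\Omega$, the new arcs define a non-crossing matching $N$ on some of the ends of the old pieces. We check the condition of Proposition 3.1 for a normal curve $\delta$. We may assume that $\delta$ visits the strips only at its ends, since otherwise we can split it at the boundary and add the inequalities for its parts.

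- Suppose one of the two boundary arcs between the ends of $\delta$ contains no piece end on $J$. Then $\delta$ separates every old piece from $I$ to $J$ that has an end in this arc. Only the ends of pieces from $I$ to $J$ have been rematched, so $\delta$ separates no more pairs of $N$ than old pieces. The condition follows from the existence of the old pieces. The same holds with $I$ and $J$ exchanged.
- Otherwise $\delta$ runs from $I$ to $J$. If it passes $j$ vertices, then $d_\Delta(I,J)\le2j+2$. Hence $j\ge2m\ge|N|$.

Thus $N$ can be routed in $K$. Together with the retained pieces outside $\Omega$, this gives a solution that uses no new vertex of $R$. A discarded segment starts along a piece from $I$ to $J$, so it contains a vertex of $R$, and this vertex is no longer used. This contradicts the choice of $\mathcal P$. ∎

**Lemma 6.4.** *Fix a constant $\mu\ge1$ and a node $z$ of a branch $e$. There are at most $2^{O(h)}\log n$ skeleton pieces whose ends $x,y$ are inner nodes of branches and satisfy $x\in e$ and $|x-z|\le\mu\, d_\Delta(x,y)$.*

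*Proof.* Only $O(1)$ such pieces have $d_\Delta(x,y)<64$. For the rest, fix the skeleton path, the two sides, and a power of two $\rho$ with $\rho\le d_\Delta(x,y)<2\rho$. There are $O(h^2\log n)$ choices.

The ends $x$ lie in a subpath of length $O(\rho)$. By the triangle inequality and Observation 6.1, so do the ends $y$. Split both subpaths into $O(1)$ parts of at most $m=\rho/16$ nodes. Two parts joined by one of our pieces are at $d_\Delta$-distance at least $\rho-2m\ge4m+2$, so Lemma 6.3 applies. ∎

**Corollary 6.5.** *There are at most $2^{O(h)}\log n$ global skeleton pieces.*

*Proof.* Only $O(h)$ of them end at a junction. If $x$ and $y$ lie on different branches, then by Observation 6.1, $x$ is within $d_\Delta(x,y)$ of an end of its branch. Apply Lemma 6.4 to the ends of all branches. ∎

From now on, $X=2^{O(h)}\log^2n$ denotes a fixed upper bound on the quantities of this order that appear below.

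When we read words along $R$, we move each vertex node slightly into one of its corners, and we stop at $\partial\Sigma$ instead of at a hole. A curve in $\Delta$ between two boundary points is homotopic to one that crosses only the pieces separating them. So the length of its word is at most the number of separating skeleton pieces, plus $O(1)$ for moving its ends.

## 7 Existence of a Layout with Predictable Winding

### 7.1 Belts and Rings

Fix a branch $e$. A *belt* is a cycle of $\Gamma$ that avoids $R^-\cup R^+$ and separates $R^-$ from $R^+$. Its *size* is its number of vertices of $G$. Any two nodes of a belt of size $c$ are at distance at most $c$. Order the belts by inclusion of their $R^-$ sides, written $\preceq$.

If belts exist, let $\beta^*$ be a smallest one, of size $c_0$. Put $c_i=2^ic_0$ for $0\le i\le\lceil\log n\rceil$. Choose a chain
$$\cdots\preceq\beta_1^-\preceq\beta_0^-\preceq\beta^*\preceq\beta_0^+\preceq\beta_1^+\preceq\cdots,$$
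where $\beta_i^-$ is minimal and $\beta_i^+$ is maximal among the belts of size at most $c_i$.

This takes polynomial time. A smallest belt in a given subgraph is a shortest cycle that crosses a fixed curve from $R^-$ to $R^+$ an odd number of times. To reach a minimal belt, repeatedly seek one of the allowed size that lies on the closed $R^-$ side of the current belt and omits one of its edges. Each success removes a face of $\Gamma$ from that side.

**Definition 7.1 (Ring).** The *mark* of a belt $\beta_i^\pm$ is the last node of $e$ on it. The marks appear on $e$ in the order of the chain. A *ring of scale $c_i$* is the closed region between $\beta_i^-$ and $\beta_{i-1}^-$, or between $\beta_{i-1}^+$ and $\beta_i^+$. For $i=0$, it is the region between $\beta_0^-$ and $\beta_0^+$. A ring of scale $c$ with marks $z\le z'$ is *long* if $z'-z\ge K_0c$. The absolute constant $K_0$ is fixed in Lemma 7.3.

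The two boundary belts of a ring of scale $c$ have size at most $c$. By the choice of the chain, every other belt in the ring has size greater than $c/2$. If the ring is long, its boundary belts are at distance at least $(K_0-2)c$, so it is an annulus.

**Lemma 7.2.** *Delete from $e$ the open interval between the marks of each long ring. Each of the $O(\log n)$ remaining subpaths has a word of length at most $X$ with respect to $\mathcal P$.*

*Proof.* Let $U$ be such a subpath. It suffices to count the skeleton pieces with exactly one end $x$ on the left copy of $U$. Corollary 6.5 counts the global ones. Consider a local one with other end $y$, and put $\rho=d_\Delta(x,y)\ge|x-y|$. We show that $x$ is within $O(\rho)$ of a mark or an end of $e$. Applying Lemma 6.4 to these $O(\log n)$ nodes then finishes the proof.

If $y$ is on the left side, then an end of $U$ lies between $x$ and $y$, as required.

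Let $y$ be on the right side. A shortest path from $x$ to $y$ in $\Delta$, closed up along $e$, is a closed walk of length at most $2\rho$. If it meets $R^-\cup R^+$, then $x$ is within $\rho$ of an end of $e$. Otherwise it goes once around $R^-$, so it contains a belt $\beta$ of size at most $\rho$. All nodes of $\beta$ are within $\rho$ of $x$.

Take the least $c_i$ that is at least the size of $\beta$, so that $c_i\le2\rho$. Let $z^\pm$ be the marks of $\beta_i^\pm$. If $x<z^--3\rho$, then all nodes of $\beta$ are closer to $R^-$ than any node of $\beta_i^-$. Thus $\beta\prec\beta_i^-$, contrary to minimality. By symmetry, $x\le z^++3\rho$.

So $x$ is either within $3\rho$ of $z^-$ or $z^+$, or strictly between the marks of a ring of scale at most $c_i$, or itself a mark. In the second case that ring is not long, as $x\in U$. Hence $x$ is within $2K_0\rho$ of a mark. ∎

### 7.2 Rerouting in a Ring

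Fix a direction around the annulus between $R^-$ and $R^+$. For a layout or an arc system, let $w_e$ be the word of $e$. Let $a_e$ be the word of the loop that starts at node 0 of $e$ and goes once around this annulus.

Choose disjoint simple closed curves, one for each branch, each meeting $R$ in a single crossing with its branch. Let $\mathrm{Tw}_e$ be the Dehn twist along the curve of $e$, directed so that it changes $w_e$ to $a_ew_e$. These twists commute and act on arc systems and on types. The twist $\mathrm{Tw}_e$ changes no word $a_{e'}$, and no word $w_{e'}$ with $e'\ne e$. If $a_e=1$, it does not change the type.

Consider a layout with $a=a_e\ne1$. On the universal cover of the annulus, it lifts to a map $\Phi$ from faces to $\widetilde T$, and one turn around the annulus multiplies $\Phi$ by $a$. Fix a lift of $e$, and normalize so that $\Phi(0)\in T$. Then $\Phi(L)\in w_eT$.

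Since $F$ acts freely, $a$ translates a line of $\widetilde T$, its *axis*, by some $W\ge1$. Let $\mathrm{dep}(x)$ be the distance from $\Phi(x)$ to the axis. Let $\mathrm{pos}(x)$ be the coordinate of the nearest point of the axis, increasing in the direction of the translation. By (L2), every belt has size at least $W$.

**Lemma 7.3.** *There are absolute constants $K_0,K_1$ with the following property. For each long ring of $e$, with marks $z<z'$, we can compute in polynomial time an integer $t$ with $|t|=O(n)$. For every layout with $a_e\ne1$, there is an integer $j$ such that:*

- *(a) $|\mathrm{pos}(z')-\mathrm{pos}(z)+(j-t)W|\le K_1W$;*
- *(b) applying $\mathrm{Tw}_e^{\,j}$ to its type gives the type of a layout with the same gluing. The new layout differs from the old one only at faces and edges of the ring that are not incident with a vertex of its boundary.*

*Proof.* Let the ring have scale $c$ and boundary belts $\beta\prec\beta'$. Call a vertex *interior* if it lies strictly between them.

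*The number $t$.* Compute a largest family of internally disjoint paths of $G$ from $\beta$ to $\beta'$ whose inner vertices are interior. Let its size be $C$. By Menger's theorem and planar duality, the ring contains a belt with $C$ vertices, all interior. Thus $C>c/2$ and $C\ge W$.

In the cover, the lifts of $z$ cut the lift of $\beta$ into consecutively numbered periods, starting from the fixed lift of $e$. Number the periods of $\beta'$ likewise, using $z'$. A lifted curve from period $m$ of $\beta$ to period $m'$ of $\beta'$ has *winding* $m-m'$. Let $t$ be the winding of one of the $C$ paths.

In the ring, a lifted curve of winding $s$ has ends that strictly interleave with those of at least $|s-t'|-1$ lifts of any path of winding $t'$. It therefore meets all these lifts. In particular, all $C$ paths have winding within 1 of $t$.

*Anchors.* Call a lifted face of the ring an *anchor* of $\beta$ or of $\beta'$ if a radial edge in the ring joins it to a vertex of that belt. Consider a walk with $\lambda$ links, all at interior vertices, from an anchor $p$ of $\beta$ to an anchor $p'$ of $\beta'$. Extend it to vertices of the belts, and let $s$ be its winding. The disjoint paths and the length of the ring give
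$$\lambda\ge C(|s-t|-2),\qquad \lambda\ge(K_0/2-2)c.\tag{1}$$
Put $D_j=d_T(\Phi(p),a^j\Phi(p'))$. By (L2), $D_0\le\lambda$. We will choose $j$ so that $D_j\le\lambda$ for all such walks. Define
$$\xi_j=\frac{\mathrm{pos}(z')-\mathrm{pos}(z)}W+j-t,\qquad o_j=\mathrm{pos}(p')+jW-\mathrm{pos}(p).$$
Then $D_j\le\mathrm{dep}(p)+\mathrm{dep}(p')+|o_j|$, with equality if $o_j\ne0$.

The boundary belts have size at most $c$. So $a$ moves $\Phi(z)$ and $\Phi(z')$ by $O(c)$, and both lie within $O(c)$ of the axis. Also, an anchor at period $m$ of $\beta$ is mapped within $O(c)$ of $a^m\Phi(z)$, and similarly for $\beta'$. Hence, for an absolute constant $\kappa$,
$$\mathrm{dep}(p)+\mathrm{dep}(p')+|o_j-W(\xi_j+t-s)|\le\kappa c.\tag{2}$$
Set $K_0=4\kappa+16$ and $K_1=4\kappa+3$.

*Case 1: $W\le C/2$.* Choose $j$ with $|\xi_j|\le1$. By (2), (1) and $W\le c$,
$$D_j\le\kappa c+W(|s-t|+1)\le(\kappa+3)c+\lambda/2\le\lambda.$$

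*Case 2: $W>C/2$.* Then $c<4W$. If $|\xi_0|\le K_1$, take $j=0$. Otherwise assume by symmetry that $\xi_0>K_1$, and choose $j<0$ with $K_1-1<\xi_j\le K_1$. If $o_j\ge0$, then $o_0>o_j$, and so $D_j\le D_0\le\lambda$. If $o_j<0$, then (2), (1) and $W\le C$ give
$$D_j\le\kappa c+W(s-t-\xi_j)\le W(|s-t|-2)\le\lambda.$$

In both cases $j$ is independent of the walk, and (a) holds.

*The new layout.* Take the center $\Phi(p)$ for each anchor $p$ of $\beta$, and the center $a^j\Phi(p')$ for each anchor $p'$ of $\beta'$. For a lifted face $f$ of the ring, let $r(f)$ list its distances to the anchors, using links at interior vertices. These radii are admissible: for anchors of different belts we have just proved the required inequality, and for anchors of the same belt it follows from (L2).

Root $\widetilde T$ at an end of the axis, and put $\Phi'(f)=\mathrm{top}(r(f))$. The map $\Phi'$ sends each anchor to its center, and by Lemma 3.2 it changes by at most 1 along each link at an interior vertex. Since $a$ fixes the root, one turn around the ring multiplies $\Phi'$ by $a$.

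Projecting $\Phi'$ to $D$ therefore redefines the layout inside the ring. Condition (L2) holds at interior vertices. Nothing changes at boundary vertices or outside the ring, where all terminal edges lie. A curve crossing the ring reads $j$ additional turns, which is the effect of $\mathrm{Tw}_e^{\,j}$. This proves (b). ∎

Let $t_e$ be the sum of the numbers $t$ over the long rings of $e$, or 0 if there are none. Let $\Lambda_{\mathcal P}$ be the arc system formed by the skeleton paths of $\mathcal P$. From now on, $a_e$ and $w_e$ refer to $\Lambda_{\mathcal P}$.

**Lemma 7.4.** *There are integers $j_e$ such that some layout has the type of $\big(\prod_e\mathrm{Tw}_e^{\,j_e}\big)\Lambda_{\mathcal P}$, and $|a_e^{\,j_e-t_e}w_e|=O(X^2\log n)$ whenever $a_e\ne1$.*

*Proof.* Start with the layout of $\mathcal P$. Apply Lemma 7.3 in turn to each long ring of each branch with $a_e\ne1$, and let $j_e$ be the sum of the exponents used for $e$.

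These steps do not disturb the quantities in part (a) for other rings. For another ring of the same branch, the values of $\Phi$ at its two marks are multiplied by the same power of $a_e$. Any other branch lies outside the modified ring and keeps its word $a_{e'}$.

Fix $e$ with $a=a_e\ne1$, and work in the original layout. The loops around the annulus at the two ends of $e$ can be drawn in $\Delta$ so that they cross only global pieces. Hence $|a|\le X$ and $|w_e^{-1}aw_e|\le X$.

The path from a vertex $y$ of $\widetilde T$ to $ay$ contains the path from $y$ to the axis and one period of the axis. Thus the paths from $\Phi(0)$ and $\Phi(L)$ to the axis have at most $X$ bridges each, and so does a period. A period also has at least one bridge, since $T$ is finite.

It follows that $\mathrm{pos}$ changes by at most $(X+1)W$ across each subpath of Lemma 7.2. Adding these bounds and the bounds (a) gives
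$$|\mathrm{pos}(L)-\mathrm{pos}(0)+(j_e-t_e)W|=O(X\log n)\,W.$$
So the path from $\Phi(0)\in T$ to $a^{j_e-t_e}\Phi(L)\in a^{j_e-t_e}w_eT$ has $O(X^2\log n)$ bridges. ∎

## 8 Enumeration of Arc Systems

The tree $R$, with its vertex nodes moved as in Section 6, cuts an arc system into disjoint *chords* of $\Delta$. Call the system *small* if it has at most $5hX$ chords and no chord has both ends on the same side.

**Lemma 8.1.** *There are a small arc system $\Lambda_0$ and integers $n_e$ such that $\Lambda_{\mathcal P}$ is isotopic to $\big(\prod_e\mathrm{Tw}_e^{\,n_e}\big)\Lambda_0$, by an isotopy fixing $\partial\Sigma$ and the junctions.*

*Proof.* Call a chord *global* if its ends do not lie on one branch. Apart from $O(h)$ short chords next to junctions, each global chord of $\Lambda_{\mathcal P}$ runs along a global piece of its own. So there are at most $X$ of them.

While some chord has both ends on the same side, push an innermost such chord across its branch. This removes two crossings and merges two chords. It does not increase the number of global chords.

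Afterwards, the only other chords join the left and right sides of a branch $e$. They are parallel and consecutive. So for some $\sigma$, each joins the $i$-th crossing of $e$ on the left to the $(i+\sigma)$-th on the right. The shift is caused by global chords, so $|\sigma|\le X$. It is nonzero, as there are no closed curves.

These chords form a spiral of $|\sigma|$ parallel strands. While there are at least $2|\sigma|$ of them, one of $\mathrm{Tw}_e^{\pm1}$ removes $|\sigma|$ of them and leaves the other chords unchanged. We end with at most $X+2h\cdot2X$ chords. ∎

**Lemma 8.2.** *In time $2^{O(h^2)}n^{O(1)}$ we can list $2^{O(h^2)}n^{O(1)}$ arc systems, each with a drawing of size $2^{O(h)}n^{O(1)}$. If a solution exists, then some layout has the type of a listed system.*

*Proof.* A small system is determined by the number of chords between each two of the $O(h)$ sides and skeleton endpoints. Chords do not cross, so only $O(h)$ of these numbers are nonzero. We try all $(hX)^{O(h)}$ possibilities and keep those that close up to arc systems.

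For each resulting $\Lambda_0$, we list all systems $\big(\prod_e\mathrm{Tw}_e^{\,m_e}\big)\Lambda_0$ with $|m_e-t_e|\le Y$. Here $Y=O(X^2\log n+hX)$ is sufficiently large. Each has $2^{O(h)}n^{O(1)}$ chords, which we draw in a triangulation of $\Delta$. The length of the list is
$$(hXY)^{O(h)}=2^{O(h^2+h\log\log n)}\le2^{O(h^2)}n^{O(1)},$$
because $h\log\log n\le h^2+(\log\log n)^2$.

Suppose a solution exists. By Lemmas 7.4 and 8.1, some layout has the type obtained from a small $\Lambda_0$ with exponents $m_e=j_e+n_e$. If $a_e=1$, we may replace $m_e$ by $t_e$ without changing the type.

Otherwise let $w_e^0$ be the word of $e$ with respect to $\Lambda_0$. Then $|w_e^0|\le5hX$ and $w_e=a_e^{n_e}w_e^0$. In a free group, $|a^m|\ge|m|$ for $a\ne1$. Therefore
$$|m_e-t_e|\le|a_e^{\,m_e-t_e}|\le|a_e^{\,j_e-t_e}w_e|+|w_e^0|\le Y.$$
So the required system is on the list. ∎

## 9 The Algorithm

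### 9.1 Execution of the Algorithm

**Step I: Preprocessing.** Apply Section 4. Run the remaining steps on each component of $G$ that contains terminals, and accept if all these runs accept.

**Step II: Steiner Tree and Rings.** If $h\ge2$, compute $R$, the rings of its branches, and the numbers $t_e$.

**Step III: Listing Arc Systems.** Compute the list of Lemma 8.2. If $h=1$, list only the empty system.

**Step IV: Testing.** Run the algorithm of Lemma 5.4 on each listed system. Accept if some test accepts, and reject otherwise.

### 9.2 Running Time and Correctness

*Proof of Theorem 1.1.* Steps I and II take time $2^{O(h)}n^{O(1)}$. Step III takes time $2^{O(h^2)}n^{O(1)}$. Step IV performs $2^{O(h^2)}n^{O(1)}$ tests, each in time $h^{O(h)}n^{O(1)}$. The total is $2^{O(h^2)}n^{O(1)}$.

If the algorithm accepts, then a solution exists by Lemma 5.4. If a solution exists, then some layout has the type of a listed system, by Lemma 8.2 or, for $h=1$, by Lemma 5.3. The test of that system accepts.

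To output the paths, go through the edges of $G$ and delete each one whose removal leaves a solvable instance. Deleting edges does not increase $h$, and the edges that remain form a solution. ∎
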